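\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HN}{\mathbb{H}_N}
\newcommand{\SN}{\mathbb{S}_N}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Na}{\mathcal{N}}
\newcommand{\tr}{\operatorname{trace}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[The Fefferman--Phong inequality for systems]{Sums of squares and the
Fefferman--Phong inequality for systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fefferman and Phong showed that a smooth nonnegative function is a finite sum
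of squares of $C^{1,1}$ functions, and that its Weyl quantization is bounded
below by $-Ch^{2}$. Both statements fail for matrix functions. We prove both,
for matrices of any size in any number of variables, under a pointwise
Nakano-type inequality on the second order Taylor polynomial that holds
automatically for scalars. For matrix functions that vanish nondegenerately,
the semidefinite form of this condition is necessary and sufficient for the
lower bound to hold after every smooth substitution, up to an arbitrarily
small multiple of the trace.

We also determine all closed convex cones of nonnegative matrices in which the
Fefferman--Phong inequality is valid. In particular, it holds for all real
symmetric $N\times N$ symbols with eigenvalue ratio at most $K$ if and only if
$K\leq\frac{N+1}{N-1}$, and for all Hermitian ones if and only if
$K\leq\frac{N}{N-1}$. The number $\frac{N+1}{N-1}$ is a threshold for
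hypoellipticity too. Below it, a possibly infinitely degenerate system is
hypoelliptic whenever its trace satisfies a superlogarithmic estimate. Above
it, hypoellipticity can fail when the trace is a sub-Laplacian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Much of the theory of degenerate scalar operators of second order rests on two
results of Fefferman and Phong \cite{FePh}. We recall them in the smooth
category. Write $C_{b}^{\infty}$ for the functions that are bounded together
with all their derivatives, $a^{w}=a^{w}(x,D)$ for the Weyl quantization, and
$a_{h}^{w}=a^{w}(x,hD)$ for $0<h\leq1$.

\begin{theorem}[Fefferman and Phong]\label{FP}
A nonnegative $a\in C_{b}^{\infty}(\R^{d})$ is a finite sum of squares of
$C^{1,1}$ functions, and if $d=2n$ then $a_{h}^{w}\geq-Ch^{2}$. A nonnegative
symbol $a\in S_{1,0}^{2}$ satisfies $a^{w}\geq-C$.
\end{theorem}

See Bony \cite{Bon1,Bon2}, Tataru \cite{Tat} and Lerner \cite{Ler} for proofs
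and refinements. The class $C^{1,1}$ cannot be replaced by $C^{2}$ when
$d\geq4$ \cite{BBCP}.

Neither result holds for all nonnegative matrix functions. Korobenko and Sawyer
\cite{KoSa2}, with a view to hypoellipticity \cite{KoSa3}, studied matrices
comparable to their diagonal. Under differential inequalities on the entries,
they wrote such a matrix as a sum of squares of $C^{2,\delta}$ vector fields
plus a \emph{quasiconformal} block, i.e.\ one whose eigenvalues are comparable
to each other. Modifying an example of Choi \cite{Cho}, they also showed that a
quasiconformal matrix function need not be a sum of squares of $C^{1,\delta}$
vector fields for any $\delta>0$.

As for the inequality, the bound $\A_{h}^{w}\geq-Ch$ holds for all nonnegative
matrix symbols by the theorem of Lax and Nirenberg \cite{LaNi}. But
Brummelhuis \cite{Bru1} showed that the Fefferman--Phong inequality is false
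for systems, and Parmeggiani \cite{Par1} found a class of such examples.
Positive results are known for systems of ordinary differential operators, by
Sung \cite{Sun}, and for certain systems of special form, by Parmeggiani; see
\cite{Par2} and the references there. The related inequality of Melin is
discussed for systems in \cite{Bru2}. This leaves the question of which
matrix functions the two results of Fefferman and Phong do extend to.

A matrix-valued quadratic form can be positive in two senses. They go by the
names of Legendre--Hadamard and Legendre in the calculus of variations, and of
Griffiths and Nakano in complex geometry. Nonnegativity of $\A$ forces its
second order Taylor polynomials to be almost nonnegative in the weaker sense.
Our main result, Theorem \ref{main}, is that the stronger sense yields both
conclusions of Fefferman and Phong. It requires no flatness, monotonicity or
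finite type condition, and nothing about the geometry of the zero set. Theorem
\ref{necessity} is a converse. Theorem \ref{cone} settles completely which
convex conic restrictions on the \emph{values} of a symbol imply the
inequality, and Theorem \ref{hypo} gives the corresponding threshold for
hypoellipticity.

Section 2 contains the statements, Section 3 the positive results, and Section
4 the counterexamples. The main dependencies are as follows.
\begin{equation*}
\fbox{$
\begin{array}{ccccc}
\fbox{Lemmas \ref{rescale}, \ref{glue}, \ref{induct}: resolutions} & & & &
\fbox{Lemmas \ref{free}, \ref{negative}: vector fields}\\
\downarrow & & & \swarrow & \downarrow\\
\fbox{\fbox{Theorem \ref{main}}} & \rightarrow &
\fbox{\fbox{Theorem \ref{necessity}}} & &
\fbox{\fbox{Theorems \ref{cone} and \ref{hypo}}}
\end{array}$}
\end{equation*}

\section{Statement of main theorems}

Let $\HN$ and $\SN$ denote the Hermitian and the real symmetric $N\times N$
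matrices, and let $\I$ be the identity. We always write $a=\tr\A$.

\subsection{The Nakano condition}

A quadratic form $\Q(\zeta)=\sum Q_{jk}\zeta_{j}\zeta_{k}$ on $\R^{m}$, with
$Q_{jk}=Q_{kj}\in\HN$, is called \emph{Legendre} if
\begin{equation*}
\sum_{j,k}\ip{Q_{jk}u_{j}}{u_{k}}\geq0\qquad\text{for all }u_{1},\dots,u_{m}\in\C^{N}.
\end{equation*}
The inequality $\Q\succcurlyeq0$ only tests vectors of the form
$u_{j}=\zeta_{j}e$. For a smooth $\A:\R^{d}\to\HN$, a vector $u_{0}\in\C^{N}$
and $u=(u_{1},\dots,u_{d})\in(\C^{N})^{d}$, define at each point
\begin{equation*}
\Na_{\A}(u_{0},u)\equiv\ip{\A u_{0}}{u_{0}}
+\re\sum_{j}\ip{\partial_{j}\A\,u_{j}}{u_{0}}
+\frac12\sum_{j,k}\ip{\partial_{j}\partial_{k}\A\,u_{j}}{u_{k}}.
\end{equation*}
Thus $\Na_{\A}\geq0$ means that the homogenized Taylor polynomial
\begin{equation*}
T_{\A}(\zeta_{0},\zeta)\equiv\zeta_{0}^{2}\A+\zeta_{0}(\zeta\cdot\nabla)\A
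+\tfrac12(\zeta\cdot\nabla)^{2}\A
\end{equation*}
is Legendre.

\begin{definition}
Let $\A\in C_{b}^{\infty}(\R^{d};\HN)$ be nonnegative. We say that $\A$ is
\emph{Nakano positive} if there are $\varepsilon,M>0$ such that, at every point,
\begin{equation}\label{nakano}
\Na_{\A}(u_{0},u)\geq\varepsilon\,\Na_{a\I}(u_{0},u)-M\sqrt{a}\,|u|^{2}
\qquad\text{for all }u_{0},u.
\end{equation}
We say that $\A$ is \emph{Nakano nonnegative} if $\A+\varepsilon a\I$ is Nakano
positive for every $\varepsilon>0$.
\end{definition}

Every nonnegative scalar function is Nakano positive. Taking $u=0$ shows that a
Nakano positive matrix function is quasiconformal.

We often use the Glaeser--Malgrange inequality
$|\nabla\B|\lesssim|\B|^{1/2}$ for nonnegative $\B\in C^{2}$. It holds at a
fixed distance from the boundary of the domain, and follows from the scalar
inequality for $\ip{\B e}{e}$. For a smooth map $\Phi$ and a smooth real
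function $\varphi$, the chain and product rules give
\begin{align}
\Na_{\B\circ\Phi}(u_{0},u)&=\Na_{\B}(u_{0},\Phi'u)+O\big(|\nabla\B||u|^{2}\big),
\label{chain}\\
\Na_{\varphi^{2}\B}(u_{0},u)&=\Na_{\B}\Big(\varphi u_{0}+\sum_{j}\partial_{j}\varphi\,u_{j},\ \varphi u\Big)
+O\big(|\varphi|(|\B|+|\nabla\B|)|u|^{2}\big).\label{product}
\end{align}
Applying these to $\B=\A-\varepsilon a\I$, we see that Nakano positivity is
preserved by composition with maps in $C_{b}^{\infty}$, and by multiplication
with squares of functions in $C_{b}^{\infty}$. The next lemma explains the size
of the error term in (\ref{nakano}).

\begin{lemma}\label{scalar}
If $b\in C_{b}^{\infty}(\R^{d})$ is nonnegative, then
$T_{b}(\zeta_{0},\zeta)\geq-C\sqrt{b}\,|\zeta|^{2}$, and hence
$\Na_{b\I}\geq-C\sqrt{b}\,|u|^{2}$. The constant depends only on a bound for
$\nabla^{4}b$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a unit vector. The cubic Taylor polynomial of $b(x+t\zeta)$
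becomes nonnegative on $\R$ after adding $C_{1}t^{4}$. The sum is therefore
$|\alpha+\beta t+\gamma t^{2}|^{2}$ for complex numbers with
$|\alpha|^{2}=b(x)$ and $|\gamma|^{2}=C_{1}$. Its part of degree at most two is
$T_{b}(1,t\zeta)=|\alpha+\beta t|^{2}+2\re(\alpha\bar\gamma)t^{2}$, which gives
the first claim by homogeneity. For the second, sum over the real and imaginary
parts of the $N$ components.
\end{proof}

\subsection{The sum of squares and positivity theorem}

\begin{theorem}\label{main}
Suppose $\A\in C_{b}^{\infty}(\R^{d};\HN)$ is Nakano positive.
\begin{enumerate}
\item There are finitely many $X_{j}\in C^{1,1}(\R^{d};\C^{N})$, real if $\A$
is real, such that $\A=\sum_{j}X_{j}X_{j}^{\ast}$.
\item If $d=2n$, there are positive constants $c,C,C'$ such that
\begin{equation*}
\A_{h}^{w}\geq c\,a_{h}^{w}-Ch^{2}\geq-C'h^{2},\qquad0<h\leq1.
\end{equation*}
\end{enumerate}
The constants and the number of squares depend only on $d,N,\varepsilon,M$ and
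on bounds for $\A$ and its derivatives.
\end{theorem}

\begin{corollary}\label{classical}
Let $\A\in S_{1,0}^{2}(\R^{n};\HN)$ be nonnegative. Suppose that the functions
$\Lambda^{-2}\A(x,\Lambda\xi)$ satisfy (\ref{nakano}) for
$\frac14\leq|\xi|\leq4$, uniformly in $\Lambda\geq1$. Then
$\A^{w}\geq c\,a^{w}-C\geq-C'$.
\end{corollary}

Here is a sufficient condition that involves no derivatives, and in which the
size of the matrix plays no role.

\begin{corollary}\label{any size}
Suppose $b\I\preccurlyeq\A\preccurlyeq Kb\I$, where
$\A,b\in C_{b}^{\infty}(\R^{d})$, $b\geq0$ and $1\leq K<1+\frac{2}{d+1}$. Then
$\A$ is Nakano positive.
\end{corollary}

Whether a lower bound holds for one particular symbol depends on its position
relative to the symplectic form. To obtain a property of the matrix function
alone, we ask for the bound after every substitution, as it holds for scalars.

\begin{theorem}\label{necessity}
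For nonnegative $\A\in C_{b}^{\infty}(\R^{d};\HN)$, each of the following
conditions implies the next.
\begin{enumerate}
\item $\A$ is Nakano nonnegative.
\item For all $n$, all $\Phi\in C_{b}^{\infty}(\R^{2n};\R^{d})$ and all
$\varepsilon>0$, there is $C$ such that
\begin{equation*}
\big((\A+\varepsilon a\I)\circ\Phi\big)_{h}^{w}\geq-Ch^{2},\qquad0<h\leq1.
\end{equation*}
\item $\Na_{\A}\geq0$ at every zero of $\A$.
\end{enumerate}
The three conditions are equivalent if $a$ is bounded away from zero near
infinity, and its zero set is a submanifold along which the transversal Hessian
of $a$ is nondegenerate.
\end{theorem}

\begin{remark}
We do not claim that (1) is necessary for (2) when the zeros are degenerate.
Also, Theorems \ref{main} and \ref{necessity} address the points where the
whole matrix degenerates, and give no lower bound for $\A_{h}^{w}$ itself
when only some of its eigenvalues vanish. The next theorem has neither
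restriction.
\end{remark}

\subsection{The cone theorem}

\begin{theorem}\label{cone}
Let $\Gamma\subset\HN$ be a closed convex cone of nonnegative matrices. The
following are equivalent.
\begin{enumerate}
\item There are finitely many vectors $e_{i}\in\C^{N}$, and real linear forms
$\ell_{i}$ that are nonnegative on $\Gamma$, such that
$H=\sum_{i}\ell_{i}(H)\,e_{i}e_{i}^{\ast}$ for all $H\in\Gamma$.
\item In every dimension, every $\Gamma$-valued function in $C_{b}^{\infty}$ is
Nakano nonnegative.
\item In every dimension, $\A^{w}$ is bounded below for every $\Gamma$-valued
symbol $\A\in S_{1,0}^{2}$.
\end{enumerate}
If (1) fails, then (3) fails for a differential operator on $\R^{2N+1}$, or on
$\R^{N+1}$ when $\Gamma\subset\SN$, whose coefficients are polynomials near the
origin.
\end{theorem}

Decompositions of the kind in (1) go back to Motzkin and Wasow \cite{MoWa}.
Call a nonnegative matrix $K$\emph{-quasiconformal} if its extreme eigenvalues
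satisfy $\lambda_{\max}\leq K\lambda_{\min}$. These matrices form a closed
convex cone.

\begin{corollary}\label{sharp}
Let $N\geq2$. The Fefferman--Phong inequality holds, in all dimensions, for all
$K$-quasiconformal symbols in $S_{1,0}^{2}$ with values in $\SN$ if and only if
$K\leq\frac{N+1}{N-1}$. For symbols with values in $\HN$ the necessary and
sufficient condition is $K\leq\frac{N}{N-1}$.
\end{corollary}

\subsection{The hypoellipticity theorem}

On an open set $U\subset\R^{n}$ consider a system and its scalar trace,
\begin{equation*}
P=-\sum_{j,k}\partial_{j}A_{jk}(x)\partial_{k},\qquad
L=-\sum_{j,k}\partial_{j}\big(\tr A_{jk}(x)\big)\partial_{k},\qquad
A_{jk}=A_{kj}\in C^{\infty}(U;\SN).
\end{equation*}
Its principal symbol is $\A(x,\xi)=\sum A_{jk}(x)\xi_{j}\xi_{k}$. Let
$\lambda(\xi)=\ln(e+|\xi|^{2})$. We say that $L$ is \emph{superlogarithmic} if
for each compact $E\subset U$ and each $\eta>0$,
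\begin{equation}\label{superlog}
\|\lambda(D)f\|^{2}\leq\eta\ip{Lf}{f}+C_{E,\eta}\|f\|^{2},\qquad f\in C_{c}^{\infty}(E).
\end{equation}
This is Morimoto's condition \cite{Mor}. It holds for subelliptic operators,
and for many infinitely degenerate ones, such as those whose matrix is
comparable to $\operatorname{diag}(1,1,e^{-|x_{1}|^{-\sigma}})$ with
$0<\sigma<1$; see \cite{Mor,Chr}.

\begin{theorem}\label{hypo}
Let $N\geq2$.
\begin{enumerate}
\item If $\A(x,\xi)$ is $K$-quasiconformal with $K<\frac{N+1}{N-1}$, and $L$ is
superlogarithmic, then $P$ is hypoelliptic.
\item For every $K>\frac{N+1}{N-1}$ there is a system $P$ with polynomial
coefficients and $K$-quasiconformal symbol that is not hypoelliptic, although
$-L$ is a sum of squares of vector fields satisfying H\"{o}rmander's bracket
condition.
\end{enumerate}
\end{theorem}

We do not decide hypoellipticity at $K=\frac{N+1}{N-1}$.

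\section{Square resolutions}

We will write $\A=\sum G_{ij}\tau_{i}\tau_{j}$, where the $\tau_{j}$ are real
scalar functions whose squares add up to the trace. The block matrix $[G_{ij}]$
will be nonnegative, and \emph{each of its blocks will be Hermitian}. This last
property removes the terms of order $h$ from the quantization. The $\tau_{j}$
come from the induction on the number of variables of Fefferman and Phong, in
the form given by Bony \cite{Bon1} and Tataru \cite{Tat}. To carry the matrix
through this induction, we enlarge it by one block row each time a variable is
eliminated.

Let $B_{r}$ be the ball of radius $r$ about the origin of $\R^{d}$. A
\emph{datum of type} $(p,k)$ consists of a smooth function $b>0$ and smooth
$\HN$-valued functions $F_{\alpha\beta}=F_{\beta\alpha}$,
$0\leq\alpha,\beta\leq p$, such that $b,F_{00},F_{10},\dots,F_{p0}$ depend only
on $x_{1},\dots,x_{k}$. From now on the indices $\alpha,\beta$ run from $1$ to
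$p$. For $v=(v_{1},\dots,v_{p})$ and $u=(u_{1},\dots,u_{k})$, with entries in
$\C^{N}$, put
\begin{equation*}
\Na_{F}(u_{0},v,u)\equiv\Na_{F_{00}}(u_{0},u)
+2\re\sum_{\alpha}\Big\langle F_{\alpha0}u_{0}+\sum_{j}\partial_{j}F_{\alpha0}u_{j},\,v_{\alpha}\Big\rangle
+\sum_{\alpha,\beta}\ip{F_{\alpha\beta}v_{\alpha}}{v_{\beta}}.
\end{equation*}
The datum is \emph{admissible} if, for some $0<\varepsilon'\leq\varepsilon$ and
some $M$,
\begin{equation}\label{admissible}
|F_{00}|\leq Mb,\qquad
\Na_{F}(u_{0},v,u)\geq\varepsilon\Na_{b\I}(u_{0},u)+\varepsilon'|v|^{2}-M\sqrt{b}\,|u|^{2}.
\end{equation}
A positive constant is \emph{controlled} if it depends only on
$d,N,p,\varepsilon,\varepsilon',M$ and upper bounds for $b$, $F$ and their
derivatives. It may not depend on a lower bound for $b$. Setting $u=0$ shows
that the full block matrix of $F$ is positive definite, and so
\begin{equation}\label{off}
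|F_{\alpha0}|\leq C\sqrt{b}.
\end{equation}
We define the Schur complement $S_{F}\succcurlyeq\varepsilon b\I$ by
$\ip{S_{F}u_{0}}{u_{0}}=\min_{v}\Na_{F}(u_{0},v,0)$.

\begin{definition}
A \emph{resolution at scale} $\mu$ of the datum, on an open set, consists of
smooth real functions $\tau_{p+1},\dots,\tau_{q}$, smooth $\HN$-valued functions
$G_{ij}=G_{ji}$ for $1\leq i,j\leq q$, and a smooth rectangular matrix function
$W$, with the following properties.
\begin{enumerate}
\item[(R1)] The block matrix $G=[G_{ij}]$ is nonnegative, and
\begin{equation*}
F_{\alpha\beta}=G_{\alpha\beta},\quad
F_{\alpha0}=\sum_{j>p}G_{\alpha j}\tau_{j},\quad
F_{00}=\sum_{i,j>p}G_{ij}\tau_{i}\tau_{j},\quad
b=\sum_{j>p}\tau_{j}^{2}.
\end{equation*}
\item[(R2)] For each $j>p$ and each $x$ there is $r_{j}(x)\in[c\mu,1]$ such that
for all $l\geq0$ and $1\leq i\leq j$,
\begin{equation*}
|\nabla^{l}\tau_{j}(x)|\leq C_{l}\,r_{j}(x)^{2-l},\qquad
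|\nabla^{l}G_{ij}(x)|\leq C_{l}\,r_{j}(x)^{-l}.
\end{equation*}
\item[(R3)] $S_{F}=W^{\ast}W$ and $\|W\|_{C^{2}}\leq C$.
\end{enumerate}
We require $q$, the number of rows of $W$, and the constants to be controlled.
\end{definition}

\subsection{Three lemmas}

\begin{lemma}\label{rescale}
Let $0<r\leq1$. Substitute $x=x_{0}+ry$, and multiply
$b,F_{00},F_{\alpha0},F_{\alpha\beta}$ by $r^{-4},r^{-4},r^{-2},1$
respectively. This preserves (\ref{admissible}) with the same constants. A
resolution of the rescaled datum at scale $\mu/r$ yields a resolution of the
original one at scale $\mu$, in which $r_{j}\leq r$ and
$|\nabla^{l}W|\leq Cr^{2-l}$ for $l\leq2$.
\end{lemma}

\begin{proof}
The form of the rescaled datum is $\Na_{F}(r^{-2}u_{0},v,r^{-1}u)$, and
similarly for $b$. To transfer a resolution, multiply $\tau_{j}$ and $W$ by
$r^{2}$, multiply $r_{j}$ by $r$, and keep $G$.
\end{proof}

\begin{lemma}\label{glue}
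Let $\{D_{\nu}\}$ be a locally finite collection of balls, with radii
$t_{\nu}\leq1$, that splits into a controlled number of families of disjoint
balls. Let $\chi_{\nu},\tilde\chi_{\nu}\in C_{c}^{\infty}(D_{\nu})$ be real,
with derivatives of order $l$ bounded by $C_{l}t_{\nu}^{-l}$. Assume
$\tilde\chi_{\nu}\chi_{\nu}=\chi_{\nu}$, and $\sum\chi_{\nu}^{2}=1$ on an open
set $O$. Suppose that on each $D_{\nu}$ the datum has a resolution at scale
$\mu$, with $r_{j}\leq Ct_{\nu}$ and $|\nabla^{l}W|\leq Ct_{\nu}^{2-l}$ for
$l\leq2$. Then it has a resolution at scale $\mu$ on $O$.
\end{lemma}

\begin{proof}
Pad the local resolutions with zeros so that they have the same size. Give each
family its own consecutive set of indices $j>p$, and its own set of rows of
$W$. For the indices and rows belonging to one family, define
\begin{equation*}
\tau_{j}=\sum\chi_{\nu}\tau_{j}^{\nu},\quad
G_{\alpha j}=\sum\chi_{\nu}G_{\alpha j}^{\nu},\quad
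G_{ij}=\sum\tilde\chi_{\nu}^{2}G_{ij}^{\nu},\quad
W=\sum\chi_{\nu}W^{\nu},
\end{equation*}
where the sums are over that family. Put $G_{\alpha\beta}=F_{\alpha\beta}$, and
$G_{ij}=0$ when $i$ and $j$ belong to different families.

The value of the form $G$ at a vector $(v,z)$ is the sum over all $\nu$ of the
values of $G^{\nu}$ at $(\chi_{\nu}v,\tilde\chi_{\nu}z^{(\nu)})$, where
$z^{(\nu)}$ is the part of $z$ belonging to the family of $D_{\nu}$. Hence
$G\succcurlyeq0$. The identities in (R1) and (R3) follow from
$\sum\chi_{\nu}^{2}=1$. The bounds follow from the product rule, with
$r_{j}=r_{j}^{\nu}$ on the balls of the family of $j$, and $r_{j}=1$ elsewhere.
\end{proof}

\begin{lemma}\label{induct}
An admissible datum on $B_{1}$ with $b\geq\mu^{4}$ has a resolution at scale
$\mu$ on $B_{1/2}$. If $F$ is real, then so is $W$.
\end{lemma}

\begin{proof}
We use induction on $k$, for all $p$ simultaneously. Every formula below
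preserves real matrices.

\textbf{Step 1: choice of scale.} Let $C_{4}$ be a controlled constant such
that $b(y)$ differs from its cubic Taylor polynomial at $x$ by at most
$C_{4}|x-y|^{4}$. Fix a controlled $C_{0}\geq32C_{4}+2$ with
$b\leq8^{-4}C_{0}$. For $x\in B_{3/4}$ let $\rho(x)$ be the least
$r\in(0,\frac18]$ such that
\begin{equation*}
\sup_{B(x,r)}b\leq C_{0}r^{4}.
\end{equation*}
Equality holds at $r=\rho(x)$, and $\rho\geq C_{0}^{-1/4}\mu$.

The cubic Taylor polynomial at $x$ is bounded by $2C_{0}\rho(x)^{4}$ on
$B(x,\rho(x))$. So for $R\geq\rho(x)$ it is bounded by $C_{d}C_{0}\rho(x)R^{3}$
on $B(x,2R)$, where $C_{d}\geq1$ depends only on $d$. It follows that
$b\leq C_{0}R^{4}$ on $B(x,2R)\cap B_{1}$ whenever $R\geq2C_{d}\rho(x)$, and
therefore
\begin{equation*}
\rho(y)\leq\max\{2C_{d}\rho(x),|x-y|\},\qquad x,y\in B_{3/4}.
\end{equation*}
Using this also with $x$ and $y$ interchanged, we get $\rho(y)\approx\rho(x)$
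when $|x-y|<\rho(x)$. Thus $\rho$ is slowly varying. For any small controlled
$c$, the usual Whitney construction \cite[Section 1.4]{Hor} then gives balls
$B(x_{\nu},c\rho(x_{\nu}))$ and cutoffs as in Lemma \ref{glue}, with
$O=B_{1/2}$.

By Lemmas \ref{rescale} and \ref{glue}, it suffices to rescale by
$\rho(x_{0})$ about a point $x_{0}$, and to resolve the rescaled datum at scale
$\mu/\rho(x_{0})$ on a ball of controlled radius about the origin. We keep the
notation $b,F,\mu$ for the rescaled objects. On $B_{1}$ we now have
$\sup b=C_{0}$, and $F$ is bounded by (\ref{admissible}) and (\ref{off}).
Rescaling has not increased the derivatives of $b$ and $F_{00}$ of order at
least four, those of $F_{\alpha0}$ of order at least two, or those of
$F_{\alpha\beta}$. By interpolation, all derivatives of the rescaled datum are
controlled. Let $\eta\leq\frac12$ be a small controlled constant, to be fixed
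in Step 3.

\textbf{Step 2: the case $b(0)\geq\eta$.} Here $b\geq\eta/2$ on a ball of
controlled radius. On this ball take $q=p+1$, $r_{q}=1$ and
\begin{equation*}
\tau_{q}=\sqrt{b},\qquad G_{\alpha q}=\frac{F_{\alpha0}}{\sqrt{b}},\qquad
G_{qq}=\frac{F_{00}}{b},\qquad W=S_{F}^{1/2}.
\end{equation*}
The matrix $G$ is congruent to the block matrix of $F$, so this is a
resolution. If $k=0$ then $b\equiv C_{0}$, and only this case occurs.

\textbf{Step 3: the case $b(0)<\eta$.} Choose $|y|\leq1$ with $b(y)=C_{0}$. Then
\begin{equation*}
C_{0}\leq b(y)+b(-y)\leq2b(0)+(y\cdot\nabla)^{2}b(0)+2C_{4}.
\end{equation*}
After rotating the first $k$ variables we therefore have
$\partial_{k}^{2}b(0)\geq1$, while $|\nabla b(0)|\leq C\sqrt{\eta}$. Write
$x'=(x_{1},\dots,x_{k-1})$. For small $\eta$, the implicit function theorem
solves $\partial_{k}b=0$ in the form $x_{k}=X(x')$ on a ball of controlled
radius, with $|X(0)|\leq C\sqrt\eta$. By Taylor's formula,
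\begin{equation*}
b=b'(x')+(x_{k}-X(x'))^{2}g(x',x_{k}),\qquad g\geq\tfrac14,
\end{equation*}
where $b'(x')=b(x',X(x'))\geq\mu^{4}$ and $b'(0)\leq\eta$.

Take $(x_{k}-X)\sqrt{g}$ as the new $k$th coordinate, and leave the others
unchanged. This change of variables and its inverse have controlled
derivatives. By the chain rule as in (\ref{chain}), together with
$|\nabla F_{00}|+|\nabla b|\leq C\sqrt{b}$, the datum remains admissible of
type $(p,k)$, with a larger controlled $M$. None of these constants depends on
$\eta$. In the new coordinates
\begin{equation*}
b=x_{k}^{2}+b'(x').
\end{equation*}

Denote the index $p+1$ by $\ast$. Taylor's formula in $x_{k}$ defines a datum
$(b',F')$ of type $(p+1,k-1)$, with controlled derivatives, by
\begin{align*}
F_{\alpha\beta}&=F_{\alpha\beta}',\\
F_{\alpha0}&=F_{\alpha0}'(x')+x_{k}F_{\alpha\ast}',\\
F_{00}&=F_{00}'(x')+2x_{k}F_{\ast0}'(x')+x_{k}^{2}F_{\ast\ast}'.
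\end{align*}
All the new blocks are Hermitian, and $|F_{00}'|\leq Mb'$. Write
$u=(u',u_{k})$. Differentiating the last two lines shows that \emph{on the
hyperplane} $x_{k}=0$,
\begin{equation}\label{key}
\Na_{F'}\big(u_{0},(v,u_{k}),u'\big)=\Na_{F}(u_{0},v,u),\qquad
\Na_{b\I}(u_{0},u)=\Na_{b'\I}(u_{0},u')+|u_{k}|^{2}.
\end{equation}
When we leave this hyperplane, only the blocks of $F'$ with two nonzero indices
change, and they change by $O(|x_{k}|)$. Moreover
$\sqrt{b'}\leq C(\sqrt\eta+\delta)$ on $B_{\delta}$. So (\ref{admissible}) and
(\ref{key}) give, on $B_{\delta}$ and with $v'=(v,u_{k})$,
\begin{equation*}
\Na_{F'}(u_{0},v',u')\geq\varepsilon\Na_{b'\I}(u_{0},u')
+\big(\varepsilon'-C(\sqrt\eta+\delta)\big)|v'|^{2}-M\sqrt{b'}\,|u'|^{2}.
\end{equation*}
Fix a small controlled $\delta$ with $C\delta\leq\varepsilon'/4$. Then fix
$\eta$ so small that $C\sqrt\eta\leq\varepsilon'/4$, and that the ball
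$B_{\delta/2}$ of the new coordinates contains a ball of controlled radius about
the old origin. This is possible because the two origins are $O(\sqrt\eta)$
apart.

Now $(b',F')$ is admissible on $B_{\delta}$, with $\varepsilon'/2$ in place of
$\varepsilon'$. By the induction hypothesis and Lemma \ref{rescale}, it has a
resolution $\tau_{p+2},\dots,\tau_{q}$, $G$, $W'$ on $B_{\delta/2}$. Keep the
same $G$, and add the function $\tau_{\ast}=x_{k}$ with $r_{\ast}=1$. The
definition of $F'$ shows that (R1) and (R2) hold for $(b,F)$.

For (R3), complete the square to obtain
\begin{equation*}
\min_{v}\Na_{F'}\big(u_{0},(v,v_{\ast}),0\big)
=\ip{S_{F'}u_{0}}{u_{0}}+\big|E^{1/2}(v_{\ast}+Ju_{0})\big|^{2}.
\end{equation*}
Here $E\succcurlyeq\frac{\varepsilon'}{2}\I$ and $J$ have controlled
derivatives, because the part of $F'$ with nonzero indices is bounded below by
$\varepsilon'/2$. Since
$\Na_{F}(u_{0},v,0)=\Na_{F'}(u_{0},(v,x_{k}u_{0}),0)$, we obtain $W$ by
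appending the rows of $E^{1/2}(x_{k}\I+J)$ to $W'$. Finally we return to the
old coordinates. This preserves (R1) and (R3), and also (R2) since $r_{j}\leq1$.
\end{proof}

\subsection{Proof of the sum of squares and positivity theorem}

Let $S_{h}$ be the class of matrix symbols with $|\nabla^{l}g|\leq C_{l}h^{-l/2}$
for all $l\geq0$. We use three standard facts, each of which reduces to the case
$h=1$ by a dilation; see \cite{Bon1} and \cite[Chapter 2]{Ler}. The constants in
them depend only on the relevant seminorms.
\begin{enumerate}
\item[(W1)] If $g\in S_{h}$, then $\|g_{h}^{w}\|_{L^{2}\to L^{2}}\leq C$.
\item[(W2)] If $\nabla^{2}g_{1},\nabla^{2}g_{2}\in S_{h}$, then
$(g_{1})_{h}^{w}(g_{2})_{h}^{w}=\big(g_{1}g_{2}+\frac{h}{2i}\{g_{1},g_{2}\}\big)_{h}^{w}+O(h^{2})$
in operator norm.
\item[(W3)] If $g\succcurlyeq0$ and $h\nabla^{2}g\in S_{h}$, then
$g_{h}^{w}\geq-C$.
\end{enumerate}
The first is the Calder\'{o}n--Vaillancourt theorem. The second holds because
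the remainder in the composition formula involves only $\nabla^{2}g_{1}$ and
$\nabla^{2}g_{2}$. The third holds because the anti-Wick quantization of $g$ is
nonnegative, and its Weyl symbol differs from $g$ by an element of $S_{h}$.

\begin{proof}[Proof of Theorem \ref{main}]
For $0<\mu\leq1$ and $0<\theta\leq\varepsilon$ put
\begin{equation*}
b=a+\mu^{4},\qquad F_{00}=\A-\varepsilon a\I+\theta b\I.
\end{equation*}
By (\ref{nakano}), $\Na_{F_{00}}\geq\theta\Na_{b\I}-M\sqrt b\,|u|^{2}$. So this
is an admissible datum of type $(0,d)$ on every unit ball, uniformly in $\mu$.
Lemmas \ref{induct} and \ref{glue} give a resolution at scale $\mu$ on all of
$\R^{d}$, with constants independent of $\mu$.

To prove (1), take $\theta=\varepsilon$. Then
$\A+\varepsilon\mu^{4}\I=W_{\mu}^{\ast}W_{\mu}$, where the matrices $W_{\mu}$
have a fixed size and are bounded in $C^{2}$. A subsequence converges as
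$\mu\to0$ to some $W\in C^{1,1}$, and the columns of $W^{\ast}$ are the
required vector fields.

To prove (2), take $\theta=\varepsilon/2$ and $\mu=R\sqrt{h}$, where $R\geq1$
will be chosen. By (W1) we may assume $h\leq R^{-2}$. For $i\leq j$, property
(R2) shows that
\begin{equation*}
\nabla^{2}\tau_{j},\qquad\nabla^{2}(G_{ij}\tau_{j}),\qquad\{G_{ij},\tau_{j}\},
\qquad R^{2}h\nabla^{2}G_{ij}
\end{equation*}
belong to $S_{h}$, uniformly in $h$ and $R$. Let $f$ be a $\C^{N}$-valued
Schwartz function, and put $z_{j}=(\tau_{j})_{h}^{w}f$ and $z=(z_{j})_{j}$. By
(W2) and (W3),
\begin{equation}\label{two facts}
\|z\|^{2}=\ip{b_{h}^{w}f}{f}+O(h^{2}\|f\|^{2}),\qquad
\ip{G_{h}^{w}z}{z}\geq-CR^{-2}\|z\|^{2}.
\end{equation}

Let $i\leq j$. Applying (W2) to $hG_{ij}$ and $\tau_{j}$, and (W1) to their
Poisson bracket, we get
\begin{equation*}
(G_{ij})_{h}^{w}z_{j}=(G_{ij}\tau_{j})_{h}^{w}f+O(h\|f\|).
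\end{equation*}
Next apply (W2) to $\tau_{i}$ and $G_{ij}\tau_{j}$. The bracket
$\{\tau_{i},G_{ij}\tau_{j}\}$ is Hermitian, because $G_{ij}$ is Hermitian and
$\tau_{i},\tau_{j}$ are real. Hence the term of order $h$ is skew-adjoint, and
\begin{equation*}
\re\ip{(G_{ij})_{h}^{w}z_{j}}{z_{i}}
=\ip{(G_{ij}\tau_{i}\tau_{j})_{h}^{w}f}{f}+O\big(h\|f\|\|z\|+h^{2}\|f\|^{2}\big).
\end{equation*}
Both sides are symmetric in $i$ and $j$, so this holds for all $i,j$. Summing,
and using (R1) and (\ref{two facts}), we obtain
\begin{equation*}
\ip{(F_{00})_{h}^{w}f}{f}\geq-CR^{-2}\|z\|^{2}-Ch\|f\|\|z\|-Ch^{2}\|f\|^{2}
\geq-\frac{\varepsilon}{4}\|z\|^{2}-C'h^{2}\|f\|^{2},
\end{equation*}
once $R$ is fixed large enough. Since $\mu^{4}=R^{4}h^{2}$, the first formula in
(\ref{two facts}) turns this into
$\A_{h}^{w}\geq\frac{\varepsilon}{4}a_{h}^{w}-Ch^{2}$. The same formula gives
$a_{h}^{w}\geq-Ch^{2}$.
\end{proof}

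\begin{proof}[Proof of Corollary \ref{classical}]
Write $1=\varphi_{0}(\xi)^{2}+\sum_{k\geq1}\varphi(2^{-k}\xi)^{2}$, with
$\varphi_{0}\in C_{c}^{\infty}$ and $\varphi$ supported in
$\frac12\leq|\xi|\leq2$. By (\ref{product}), the functions
$\varphi(\xi)^{2}4^{-k}\A(x,2^{k}\xi)$ are Nakano positive uniformly in $k$.
Theorem \ref{main} with $h=2^{-k}$ gives
\begin{equation*}
P_{k}\equiv\big(\varphi(2^{-k}\xi)^{2}(\A-ca\I)\big)^{w}\geq-C.
\end{equation*}
Let $\psi\in C_{c}^{\infty}(\R^{n}\setminus\{0\})$ be real and equal to $1$ near
the support of $\varphi$, and put $\psi_{k}=\psi(2^{-k}D)$. By the symbolic
calculus $\|P_{k}-\psi_{k}P_{k}\psi_{k}\|\leq C2^{-k}$. Now sum over $k$, using
$\sum\|\psi_{k}f\|^{2}\leq C\|f\|^{2}$. The term with $\varphi_{0}$ is bounded,
and $a^{w}\geq-C$ by Theorem \ref{FP}.
\end{proof}

\subsection{Quasiconformal matrices and hypoellipticity}

The fourth moments of the normalized measures on the unit spheres of $\R^{m}$
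and $\C^{m}$ give the identities
\begin{align}
H&=\frac{m}{2}\int\big((m+2)\ip{He}{e}-\tr H\big)\,ee^{\ast}\,de,
&&H\in\mathbb{S}_{m},\label{real avg}\\
H&=m\int\big((m+1)\ip{He}{e}-\tr H\big)\,ee^{\ast}\,de,
&&H\in\mathbb{H}_{m}.\label{complex avg}
\end{align}
The idea of using such averages to pass from the weaker to the stronger kind of
positivity is that of Demailly and Skoda \cite{DeSk}.

\begin{proof}[Proof of Corollary \ref{any size}]
Put $K_{0}=1+\frac{2}{d+1}$ and $\B=\A-\varepsilon a\I$. If $\varepsilon$ is
small, then after multiplying $b$ by a constant we have
$b\I\preccurlyeq\B\preccurlyeq K_{0}b\I$. We must show
$\Na_{\B}\geq-M\sqrt b\,|u|^{2}$. Fix a point and let
$\vartheta=\sqrt b\,|\zeta|^{2}$. Lemma \ref{scalar}, applied to
$\ip{\B e}{e}-b$ and to $K_{0}b-\ip{\B e}{e}$ for unit vectors $e$, gives
\begin{equation*}
(T_{b}-C\vartheta)\I\preccurlyeq T_{\B}\preccurlyeq(K_{0}T_{b}+C\vartheta)\I.
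\end{equation*}
So $\kappa=T_{b}+(d+1)C\vartheta$ and $\Q=T_{\B}+(d+2)C\vartheta\I$ satisfy
$\kappa\I\preccurlyeq\Q\preccurlyeq K_{0}\kappa\I$. It suffices to show that
$\Q$ is Legendre.

The last inequalities force $\kappa\geq0$. After dividing by the kernel of
$\kappa$ and changing variables linearly, $\kappa$ is the squared norm on
$\R^{m}$ for some $m\leq d+1$. The moments that give (\ref{real avg}) also give
$Q_{jk}=\frac m2\int\Q(e)\big((m+2)e_{j}e_{k}-\delta_{jk}\big)de$. With
$u_{e}=\sum e_{j}u_{j}$ we conclude that
\begin{align*}
\sum_{j,k}\ip{Q_{jk}u_{j}}{u_{k}}
&=\frac m2\int\Big((m+2)\ip{\Q(e)u_{e}}{u_{e}}-\sum_{j}\ip{\Q(e)u_{j}}{u_{j}}\Big)de\\
&\geq\frac m2\Big(\frac{m+2}{m}-K_{0}\Big)\sum_{j}|u_{j}|^{2}\geq0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{cone} and Corollary \ref{sharp}]
Assume (1) of Theorem \ref{cone}, so that
$\A=\sum\ell_{i}(\A)e_{i}e_{i}^{\ast}$ with $\ell_{i}(\A)\geq0$. Applying Lemma
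\ref{scalar} to each $\ell_{i}(\A)$ gives $\Na_{\A}\geq-C\sqrt a\,|u|^{2}$, and
hence (2). Applying Theorem \ref{FP} instead gives (3).

A $K$-quasiconformal matrix satisfies $\tr H\leq(1+(N-1)K)\lambda_{\min}$. So
with $m=N$, the scalar factor in (\ref{real avg}) is nonnegative if
$K\leq\frac{N+1}{N-1}$, and that in (\ref{complex avg}) is nonnegative if
$K\leq\frac{N}{N-1}$. By Carath\'{e}odory's theorem, the integrals can be
replaced by finite convex combinations independent of $H$. This is condition
(1).
\end{proof}

\begin{proof}[Proof of part (1) of Theorem \ref{hypo}]
For small $\varepsilon>0$, the symbol $\A-\varepsilon a\I$ is
$\frac{N+1}{N-1}$-quasiconformal. By the previous proof,
$P-\varepsilon L\I=\sum L_{i}\,e_{i}e_{i}^{\ast}$, where the $L_{i}$ are scalar
divergence form operators with nonnegative matrices. Thus $P\geq\varepsilon L$,
and (\ref{superlog}) holds for $P$. We conclude by the variable order method of
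Morimoto \cite{Mor} and Christ \cite{Chr}, checking that it applies to systems.

Let $Pf$ be smooth near $x_{0}$. We may assume that $f\in H^{-k}$ has compact
support in $U$. Take $\chi\in C_{c}^{\infty}(U)$ equal to $1$ near this support,
and cut off the coefficients of $P$ outside a neighborhood of the support of
$\chi$. Let $0\leq\varphi\leq1$ be smooth, equal to $1$ near $x_{0}$, and
compactly supported in the open set where $Pf$ is smooth. For $s>0$ and
$0<\delta\leq1$ put
\begin{equation*}
\sigma_{\delta}(x,\xi)=\langle\xi\rangle^{s\varphi(x)-k-2}\langle\delta\xi\rangle^{-s},
\qquad v=\sigma_{\delta}^{w}f\in H^{2}.
\end{equation*}
Uniformly in $\delta$, the function $v$ is bounded in $H^{-s}$. By
pseudolocality, $(1-\chi)v$ is bounded in every Sobolev space, and
$\sigma_{\delta}^{w}Pf$ is bounded in $L^{2}$.

We use the Weyl calculus \cite[Sections 18.4--18.6]{Hor} for the metric
$g=\lambda(\xi)^{2}dx^{2}+\langle\xi\rangle^{-2}d\xi^{2}$, in which each
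successive term gains a factor $\lambda/\langle\xi\rangle$. The scalar symbol
$\sigma_{\delta}$ is elliptic in $S(\sigma_{\delta},g)$, uniformly in $\delta$.
The commutator formula and a parametrix for $\sigma_{\delta}^{w}$ give, modulo
uniformly smoothing operators,
\begin{equation*}
\sigma_{\delta}^{w}P=(P+Y^{w}+Z^{w})\sigma_{\delta}^{w},\qquad
Y=-i\{\ln\sigma_{\delta},\A\},\qquad Z\in S(\lambda^{2},g).
\end{equation*}
Since $\A$ is Hermitian, $Y^{w}$ is skew-adjoint. Apply the identity to $f$,
pair with $v$, and take real parts. This yields
$\ip{Pv}{v}\leq C\|\lambda(D)v\|^{2}+C$, and the same bound follows for
$v_{0}=\chi v$. Now (\ref{superlog}) for $P$, with $\eta$ small, gives
\begin{equation*}
\|\lambda(D)v_{0}\|^{2}\leq C\|v_{0}\|^{2}+C
\leq\tfrac12\|\lambda(D)v_{0}\|^{2}+C'\|v_{0}\|_{H^{-s}}^{2}+C.
\end{equation*}
So $v$ is bounded in $L^{2}$. Letting $\delta\to0$, we find that
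$f\in H^{s-k-2}$ in the interior of $\{\varphi=1\}$, and $s$ is arbitrary.
\end{proof}

\section{Counterexamples}

\subsection{Vector fields along which gradients are almost arbitrary}

The Fourier transform of a gradient has rank one, which is why the
Legendre--Hadamard condition suffices for constant vector fields. Along
degenerate vector fields, even diagonal ones, no such constraint survives. This
is in the spirit of Helton's theorem \cite{Hel} that positivity on all tuples of
noncommuting matrices forces a sum of squares.

\begin{lemma}\label{free}
Given $m\geq1$ and $\eta>0$, there are real polynomials
$p_{j}(x_{1},\dots,x_{j-1})$, $1\leq j\leq m$, and real functions
$\phi,\psi_{1},\dots,\psi_{m}\in C_{c}^{\infty}(\R^{m})$, such that
\begin{equation*}
\|\phi\|_{L^{2}}=1,\qquad
\|p_{j}\partial_{j}\psi_{k}-\delta_{jk}\phi\|_{L^{2}}<\eta,\qquad1\leq j,k\leq m.
\end{equation*}
\end{lemma}

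\begin{proof}
By the Weierstrass theorem it suffices to find smooth $p_{j}$. Fix real
$\theta,\chi\in C_{c}^{\infty}(\R)$ with $\|\theta'\|_{L^{2}}=1$ and $\chi=1$
near $0$. For small $\sigma>0$ and large $R$, put $R_{i}=R^{2^{m-i}}$ and
\begin{equation*}
\phi=\prod_{i}\theta'(x_{i}),\qquad
p_{j}=\sigma^{j}\prod_{i<j}\theta'(x_{i}),\qquad
\psi_{k}=\sigma^{-k}\,\theta(x_{k})\prod_{i<k}\chi\Big(\frac{x_{i}}{R_{i}}\Big)\prod_{i>k}\theta'(x_{i}).
\end{equation*}
Take $R$ so large that $\chi(\cdot/R_{i})=1$ on the support of $\theta$. Then
$p_{k}\partial_{k}\psi_{k}=\phi$. If $j>k$, then $p_{j}\partial_{j}\psi_{k}$ is
$\sigma^{j-k}$ times a test function that does not depend on $\sigma$ or $R$.
If $j<k$, then
\begin{equation*}
\|p_{j}\partial_{j}\psi_{k}\|_{L^{2}}^{2}
\leq C\sigma^{2(j-k)}\frac{R_{j+1}\cdots R_{k-1}}{R_{j}}
\leq\frac{C\sigma^{2(j-k)}}{R}.
\end{equation*}
Choose first $\sigma$ small, and then $R$ large.
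\end{proof}

\begin{lemma}\label{negative}
Suppose the quadratic form $\Q$ on $\R^{m}$ is not Legendre. Then there are real
polynomial vector fields $X_{j}=c_{j}(x_{0},\dots,x_{j-1})\partial_{j}$,
$1\leq j\leq m$, on $\R^{m+1}$, generating a nilpotent Lie algebra, such that
for every neighborhood $O$ of the origin
\begin{equation}\label{minus infinity}
\inf_{0\neq f\in C_{c}^{\infty}(O;\C^{N})}\frac{\mathcal{E}(f)}{\|f\|^{2}}=-\infty,
\qquad\text{where }\ \mathcal{E}(f)\equiv\sum_{j,k}\int\ip{Q_{jk}X_{j}f}{X_{k}f}\,dx.
\end{equation}
Consequently, if $\omega\in C_{c}^{\infty}(\R^{m+1})$ is real and equals $1$ near
the origin, the Weyl quantization of
\begin{equation}\label{bad symbol}
\omega(x)^{2}\,\Q\big(c_{1}(x)\xi_{1},\dots,c_{m}(x)\xi_{m}\big)
\end{equation}
is not bounded below.
\end{lemma}

\begin{proof}
Choose $u_{j}$ with $\sum\ip{Q_{jk}u_{j}}{u_{k}}<0$, and put
$\psi=\sum\psi_{k}u_{k}$ with $\psi_{k}$ from Lemma \ref{free}. Then
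$p_{j}\partial_{j}\psi=\phi u_{j}+O(\eta)$ in $L^{2}$, so for small $\eta$
\begin{equation*}
\sum_{j,k}\int\ip{Q_{jk}\,p_{j}\partial_{j}\psi}{p_{k}\partial_{k}\psi}<0.
\end{equation*}
Choose positive integers $\gamma_{1},\dots,\gamma_{m}$ successively, so large
that
\begin{equation*}
c_{j}(x)=x_{0}^{\gamma_{j}-1}\,
p_{j}\big(x_{1}/x_{0}^{\gamma_{1}},\dots,x_{j-1}/x_{0}^{\gamma_{j-1}}\big)
\end{equation*}
are polynomials. Since $c_{j}=p_{j}$ at $x_{0}=1$, we have $\mathcal{E}(f)<0$
for $f=\beta(x_{0})\psi$, where $\beta\neq0$ is a test function supported close
enough to $1$.

The $X_{j}$ are homogeneous of degree $-1$ for the dilations that give $x_{0}$
weight $1$ and $x_{j}$ weight $\gamma_{j}$. Hence their brackets of length
greater than $\max\gamma_{j}$ vanish. Shrinking the support of $f$ by the
dilation with parameter $t$ multiplies the quotient in (\ref{minus infinity})
by $t^{-2}$, which proves (\ref{minus infinity}). Finally, since
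$Q_{jk}=Q_{kj}$, the quantization of (\ref{bad symbol}) differs from
$-\sum\partial_{k}\,\omega^{2}c_{j}c_{k}Q_{jk}\,\partial_{j}$ by a bounded
multiplication operator.
\end{proof}

\begin{remark}
For $0<\kappa<1$, the matrix
$\left[\begin{smallmatrix}\zeta_{1}^{2}&\kappa\zeta_{1}\zeta_{2}\\
\kappa\zeta_{1}\zeta_{2}&\zeta_{2}^{2}\end{smallmatrix}\right]$
is comparable to its diagonal and is a sum of squares of linear vector fields.
It is not Legendre, as $u_{1}=(0,1)$ and $u_{2}=(-1,0)$ show. So the
Fefferman--Phong inequality follows neither from a smooth sum of squares
representation, nor from comparability to a diagonal matrix with constants
arbitrarily close to one.
\end{remark}

\subsection{Necessity of the Nakano condition}

\begin{proof}[Proof of Theorem \ref{necessity}]
Condition (1) implies (2) by (\ref{chain}) and Theorem \ref{main}.

Suppose (3) fails at a zero $y$ of $\A$. For small $\varepsilon$, the function
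$\B=\A+\varepsilon a\I$ vanishes at $y$ with its gradient, and its quadratic
Taylor polynomial $\Q$ there is not Legendre. Take $c_{j}$ and $\omega$ from
Lemma \ref{negative}, with $m=d$, and put
\begin{equation*}
\Phi(x,\xi)=y+\omega(x)\omega(\xi)\big(c_{1}(x)\xi_{1},\dots,c_{d}(x)\xi_{d}\big).
\end{equation*}
The symbols $h^{-2}\B(\Phi(x,h\xi))$ are bounded by $C|\xi|^{2}$, and converge
pointwise to (\ref{bad symbol}) as $h\to0$. The Wigner function of a fixed test
function is rapidly decreasing. So by dominated convergence, (2) would bound the
quantization of (\ref{bad symbol}) from below, contradicting Lemma
\ref{negative}. Thus (2) implies (3).

Finally assume (3) and the additional hypotheses on $a$. It suffices to show
$\Na_{\B}\geq-M\sqrt a\,|u|^{2}$ for each $\B=\A+\varepsilon a\I$, since then
$\A+2\varepsilon a\I$ is Nakano positive. Outside any neighborhood of the
compact zero set this is clear, because $\B\succcurlyeq c\I$ there. Near a zero,
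(\ref{chain}) allows us to use coordinates in which the zero set is given by
$x'=(x_{1},\dots,x_{m})=0$, so that $\sqrt a\approx|x'|$. By Taylor's formula
$\B=\sum_{i,j\leq m}x_{i}x_{j}B_{ij}(x)$ with $B_{ij}=B_{ji}\in\HN$. By (3) and
nondegeneracy, the block matrix $[B_{ij}]$ is positive definite near the zero.
Put $v_{i}=x_{i}u_{0}+u_{i}$ for $i\leq m$. Then $|x'||u_{0}|\leq|v|+|u|$, and
\begin{align*}
\Na_{\B}(u_{0},u)&=\sum_{i,j\leq m}\ip{B_{ij}v_{i}}{v_{j}}
+O\big(|x'|^{2}|u_{0}||u|+|x'||u|^{2}\big)\\
&\geq c|v|^{2}-C|x'||u|\big(|v|+|u|\big)\geq-C'|x'||u|^{2}.\qedhere
\end{align*}
\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of necessity in Theorem \ref{cone} and Corollary \ref{sharp}]
We use a separation argument familiar from the theory of entanglement breaking
maps \cite{HSR}. Suppose (1) fails. Let $E$ be the span of $\Gamma$, and let
$H_{0}$ be an interior point of $\Gamma$ in $E$. Consider the linear maps
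$E\to\HN$ of the form $H\mapsto\ell(H)ee^{\ast}$, where $\ell\geq0$ on $\Gamma$,
$\ell(H_{0})=1$ and $|e|=1$. They form a compact subset of the hyperplane
$\{S:\tr S(H_{0})=1\}$, so the convex cone they generate is closed. This cone
does not contain the inclusion of $E$ in $\HN$. By separation there is a linear
map $T:\HN\to E$ with
\begin{equation}\label{T}
T(ee^{\ast})\in\Gamma\ \text{ for all }e\in\C^{N},\qquad\operatorname{Tr}T<0,
\end{equation}
where $\operatorname{Tr}T$ is the trace of $T$ as an endomorphism of $\HN$.

Then $\Q(\zeta)=T(\zeta\zeta^{\ast})$ is a $\Gamma$-valued quadratic form on
$\C^{N}=\R^{2N}$. Let $f_{1},\dots,f_{2N}$ be the standard real basis of
$\C^{N}$, and put $E_{jk}=\frac12(f_{j}f_{k}^{\ast}+f_{k}f_{j}^{\ast})$, so that
$Q_{jk}=T(E_{jk})$. Since $\sum_{j,k}\big(\tr(HE_{jk})\big)^{2}=2\tr(H^{2})$ for
$H\in\HN$, we have
\begin{equation*}
\sum_{j,k}\ip{Q_{jk}f_{j}}{f_{k}}=\sum_{j,k}\tr\big(T(E_{jk})E_{jk}\big)
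=2\operatorname{Tr}T<0.
\end{equation*}
So $\Q$ is not Legendre. The $\Gamma$-valued symbol (\ref{bad symbol}) violates
(3). The product of $\Q$ with a nonnegative cutoff equal to $1$ near the origin
violates (2), by Theorem \ref{necessity}. If $\Gamma\subset\SN$, the same
argument applies with $\SN$ and $\R^{N}$ in place of $\HN$ and $\C^{N}$, and
without the factor $2$.

For the cones of $K$-quasiconformal matrices take $T(H)=K(\tr H)\I-(K-1)H$. If
$|e|=1$, then $T(ee^{\ast})$ has eigenvalues $1$ and $K$. Moreover
\begin{equation*}
\operatorname{Tr}T=KN-(K-1)\tfrac{N(N+1)}{2}\ \text{ on }\SN,\qquad
\operatorname{Tr}T=KN-(K-1)N^{2}\ \text{ on }\HN.
\end{equation*}
So (\ref{T}) holds when $K>\frac{N+1}{N-1}$ and $K>\frac{N}{N-1}$ respectively.
\end{proof}

To pass from failure of positivity to failure of hypoellipticity, we use the
following result of Baldi, Franchi and Tesi \cite{BFT}. Let $\mathbb{G}$ be a
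Carnot group of homogeneous dimension at least two, with left-invariant
horizontal generators $Z_{j}$. Let $P$ be a left-invariant, formally
self-adjoint, nonnegative matrix differential operator on $\mathbb{G}$ that is
homogeneous of degree two. If $P$ is hypoelliptic, then it is maximally
subelliptic, meaning that for test functions $F$ supported in a fixed bounded
set,
\begin{equation}\label{maximal}
\sum_{j}\|Z_{j}F\|^{2}\leq C\big(\ip{PF}{F}+\|F\|^{2}\big).
\end{equation}

\begin{proof}[Proof of part (2) of Theorem \ref{hypo}]
For $t\geq1$ and $\zeta\in\R^{N}$ let
$\Q^{t}(\zeta)=t|\zeta|^{2}\I-(t-1)\zeta\zeta^{\ast}$. We have just seen that
$\Q^{K}$ is not Legendre. Let $X_{1},\dots,X_{N}$ be the corresponding vector
fields from Lemma \ref{negative}, and fix $f$ with $\mathcal{E}(f)<0$. The
$X_{j}$ are complete and divergence free, and generate a nilpotent Lie algebra.
Let $\mathbb{G}$ be the free nilpotent group of the same step with generators
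$Z_{1},\dots,Z_{N}$. It acts on $\R^{N+1}$ from the right, preserving Lebesgue
measure, so that $Z_{j}[f(x\cdot g)]=(X_{j}f)(x\cdot g)$.

Put $P_{t}=-\sum Q_{jk}^{t}Z_{j}Z_{k}$. In exponential coordinates the $Z_{j}$
are polynomial and divergence free. So $P_{t}$ has the form considered in
Theorem \ref{hypo}, its symbol is $t$-quasiconformal, and its trace is a
positive multiple of $-\sum Z_{j}^{2}$.

Let $\chi\neq0$ be a real test function on $\mathbb{G}$, let $\delta_{s}$ be the
group dilations, and put $F_{x}(g)=\chi(\delta_{s}g)f(x\cdot g)$. Since the
action preserves measure,
\begin{equation*}
\int_{\R^{N+1}}\ip{P_{K}F_{x}}{F_{x}}_{L^{2}(\mathbb{G})}\,dx
=\|\chi\circ\delta_{s}\|^{2}\big(\mathcal{E}(f)+O(s)\big),
\end{equation*}
and this is negative for small $s$. Thus $P_{K}$ is not nonnegative, whereas
$P_{1}$ is. As $P_{t}$ is affine in $t$, the set of $t\geq1$ with $P_{t}\geq0$
is an interval $[1,t_{0}]$, where $t_{0}<K$.

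If $P_{t_{0}}$ were hypoelliptic, it would satisfy (\ref{maximal}). Dilations
remove both the last term and the restriction on the support, giving
$\sum\|Z_{j}F\|^{2}\leq C\ip{P_{t_{0}}F}{F}$ for all test functions. But then
$P_{t}\geq0$ for some $t>t_{0}$, a contradiction. So $P_{t_{0}}$ is the required
system.
\end{proof}

\end{document}
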